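\documentclass[12pt,a4paper]{amsart}
\usepackage{fullpage,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\eps}{\varepsilon}
\newcommand{\dia}[1]{\langle #1\rangle}
\DeclareMathOperator{\primes}{Primes}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Torsion primes of elliptic curves over number fields of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

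\begin{abstract}
Let $S(d)$ be the set of primes that occur as the order of a point on an elliptic curve over a number field of degree $d$. We prove that $\max S(d)\ll_\eps d^{5/4+\eps}$ for every $\eps>0$.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Merel \cite{Me}, the order of a torsion point on an elliptic curve over a number field $K$ is bounded in terms of $[K:\Q]$ alone. We study how fast this bound grows for points of prime order.

\begin{definition}
A prime $p$ belongs to $S(d)$ if some elliptic curve over some number field $K$ of degree $d$ has a $K$-rational point of order $p$. The set of primes up to $x$ is denoted by $\primes(x)$.
\end{definition}

The sets $S(1)$, $S(2)$ and $S(3)$ were found by Mazur \cite{Ma}, Kamienny \cite{Kam} and Parent \cite{P1}. Derickx, Kamienny, Stein and Stoll \cite{DKSS} determined $S(d)$ for $4\le d\le7$, and Khawaja \cite{Kh} determined $S(8)$. For $d\ge3$ these results start from Oesterl\'e's bound
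\[ S(d)\subseteq\primes\bigl((3^{d/2}+1)^2\bigr), \]
which is proved in \cite[\S6]{DKSS} and is recorded in \cite{DS} as the best known general bound. Yap \cite{Y} has recently given a new proof that $S(d)$ is finite.

In the other direction, curves with $j=0$ show that $3d+1\in S(d)$ whenever $3d+1$ is prime. Derickx and Stoll \cite{DS} prove that $\max S(d)\le3d+1$ for large $d$, assuming conjectures on the scarcity of newforms of unexpectedly high analytic rank. For curves with integral $j$-invariant, Hindry and Silverman \cite{HS} have the unconditional bound $O(d\log d)$. Our result applies to all curves and is unconditional.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is a constant $C(\eps)$ such that
\[ S(d)\subseteq\primes\bigl(C(\eps)\,d^{5/4+\eps}\bigr)\qquad\text{for all }d\ge1. \]
\end{theorem}

\subsection*{The strategy}

Fix $0<\eps<1/10$. Throughout, $p$ is a prime that is large in terms of $\eps$. Implied constants may depend on $\eps$, and $o(1)$ refers to $p\to\infty$.

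A non-cuspidal point $x\in X_1(p)(\bar\Q)$ has \emph{low degree} if $d=[\Q(x):\Q]\le p^{1-2\eps}$. We write $h=h(x)$ for the absolute logarithmic Weil height of $j(x)$, and $D$ for the sum of the $d$ conjugates of $x$. We bound $h$ from both sides.

\begin{proposition}\label{prop:lower}
If $x$ has low degree, then $j(x)$ is not integral and $h\gg p^{3-\eps}/d^2$. In particular, $h\ge p^{1+\eps}$.
\end{proposition}

The proof compares two evaluations of $\ell$-adic integrals of products of Eisenstein series of weight one.

For the upper bound we move $x$ by an isogeny to a \emph{central} point (Definition~\ref{def:central}). The N\'eron--Tate height of $x$ in the Jacobian is about $h/6$. If the conjugates of $x$ were orthogonal, the height $\dia{D,D}$ of their sum would be about $dh/6$. Kato's theorem forces it to be much smaller.

\begin{proposition}\label{prop:NT}
If $x$ is central and has low degree, then $\dia{D,D}\le7p^{\eps-1}d^2h$.
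\end{proposition}

So there are many congruences between the conjugates of $x$. An interpolation determinant on $X_1(p)\times X_1(p)$ turns these into a height bound.

\begin{proposition}\label{prop:upper}
If $x$ is central and has low degree, then $h\ll d^3p^{2\eps-1}\log p$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $p\in S(d_0)$ be large. We show that $d_0\gg p^{4/5-\eps}$, which suffices since $\eps$ is arbitrary. We may assume that $d_0\le p^{1-2\eps}$. There is a non-cuspidal point of degree at most $d_0$ on $X_1(p)$. By Proposition~\ref{prop:lower} it is not a CM point, so Lemma~\ref{lem:central} gives a central point of degree $d\le d_0$. Propositions \ref{prop:lower} and~\ref{prop:upper} for this point give $p^{4-3\eps}\ll d^5\log p$.
\end{proof}

\subsection*{The structure of the paper}

Sections \ref{sec:prelim} and~\ref{sec:green} contain background and the local height estimates. Propositions \ref{prop:lower} and~\ref{prop:NT} are proved in Sections \ref{sec:lower} and~\ref{sec:NT}. Section~\ref{sec:corr} bounds the number of fixed points of a correspondence on $X_1(p)$. This serves as the zero estimate in Section~\ref{sec:upper}, where we prove Proposition~\ref{prop:upper}.

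\subsection*{What is new in this paper?}

The new result is Theorem~\ref{thm:main}. Its proof uses neither formal immersions nor machine computation. The main new tools are the convexity argument in Lemma~\ref{lem:convex}, the fixed point bound of Proposition~\ref{prop:nef}, and the use of Proposition~\ref{prop:NT} to reduce the cost of differentiation in Section~\ref{sec:upper}.

Several ideas come from earlier work. Parent \cite{P2} combined the winding quotient with Mumford's inequality to bound heights of quadratic points on $X_0(p)$. The operator used in Section~\ref{sec:lower} is the one of \cite[\S\S2, 7]{DKSS}. Lemma~\ref{lem:B} is in the spirit of \cite{HS}, and the use of heat kernels to bound Green functions is as in \cite{JK}. Commuting a correspondence past a Hecke operator and then applying a gonality bound goes back to work on automorphisms \cite{KeM}. Section~\ref{sec:upper} uses divisors like those of Vojta \cite{V} and an elementary form of Bost's slope inequality \cite{Bo}.

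\subsection*{Why stop at $5/4$?}

The expected exponent is $1$, and we do not reach it. Proposition~\ref{prop:NT} and the zero estimate work for all $d\le p^{1-2\eps}$, but our two bounds for $h$ are compatible once $d$ exceeds about $p^{4/5}$. To obtain the exponent $1+\eps$, it remains to exclude central points whose height lies roughly between $p^3/d^2$ and $d^3/p$.

\section{Preliminaries on modular curves}\label{sec:prelim}

Let $X=X_1(p)$ be the model over $\Q$ whose open part $Y$ classifies pairs $(E,P)$ with $P$ of order $p$. Let $J$ be its Jacobian, $g\sim p^2/24$ its genus, and $N=(p^2-1)/2$ the degree of $j$. The group $G=(\Z/p\Z)^\times/\{\pm1\}$ acts by $\dia a(E,P)=(E,aP)$. We write $\Delta_a$ for the graph of $\dia a$, and $\Delta=\Delta_1$.

For $p\nmid n$, the correspondence $T_n$ sends $(E,P)$ to the sum of its quotients by the subgroups of order $n$. With $*$ denoting the transpose,
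\begin{equation}\label{eq:hecke}
T_mT_n=\sum_{e\mid\gcd(m,n)}e\dia eT_{mn/e^2},\qquad T_n^*=\dia n^{-1}T_n.
\end{equation}
At a prime $\ell\ne p$ the curve has good reduction, and $T_\ell$ reduces to $\Frob+\dia\ell\Frob^*$ by the Eichler--Shimura relation.

There are two kinds of cusps. The \emph{wide} cusps are rational, have width $p$, and are indexed by $c\in G$. Near the cusp $c$ the universal pair is $(\Gm/q^{p\Z},q^c)$, with $q$ a local parameter. The $(p-1)/2$ \emph{narrow} cusps are conjugate and have width $1$. There the pair is $(\Gm/q^\Z,\zeta)$ with $\zeta\in\mu_p$.

By the Manin--Drinfeld theorem, all cusps have the same class $\xi$ in $\operatorname{Pic}(X_{\bar\Q})\otimes\Q$. The canonical class is $(2g-2)\xi$. For divisors $D_1,D_2$ we let $\dia{D_1,D_2}$ be the N\'eron--Tate pairing of the classes $D_i-(\deg D_i)\xi$, given by the Poincar\'e bundle. The adjoint of a correspondence is its transpose.

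By a newform we mean a normalized eigenform $f=\sum a_nq^n$ in $S_2(\Gamma_1(p))$, and $\bar f$ is the form with conjugate coefficients. We use the following results.

\begin{theorem}[Kato {\cite[Cor.~14.3]{Kato}}]\label{thm:kato}
If $L(f,1)\ne0$, then the quotient of $J$ attached to $f$ has finitely many rational points.
\end{theorem}

For $1\le a\le(p-1)/2$, let $s_a=\frac1{2\pi i}(\partial_z\log\vartheta)(a/p,\tau)$, where $\vartheta$ is the odd Jacobi theta function. This is an Eisenstein series of weight one on $X$, defined over $\Z[1/2p]$. Its value at the wide cusp represented by the integer $c$ is $\{ac/p\}-\frac12$.

\begin{theorem}[Borisov--Gunnells \cite{BG}]\label{thm:BG}
Each product $s_as_b$ is a linear combination of Eisenstein series and of newforms $f$ with $L(f,1)\ne0$.
\end{theorem}

\begin{theorem}[Abramovich \cite{A}]\label{thm:gon}
The gonality of $X_\C$ is $\gg p^2$.
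\end{theorem}

We will need to control isogenies between conjugate points.

\begin{definition}\label{def:central}
Let $x=(E,P)\in Y(\bar\Q)$ be a non-CM point. Consider the cyclic subgroups $C\subset E$ of order prime to $p$ such that $E/C$ is a Galois conjugate of $E$, and let $W$ be the set of their orders. We call $x$ \emph{central} if these orders are squarefree and pairwise distinct, and form a subgroup of $\Q^\times/\Q^{\times2}$.
\end{definition}

\begin{lemma}\label{lem:central}
If $x$ is a non-CM point, then there is a central point defined over $\Q(x)$.
\end{lemma}

\begin{proof}
This is the argument of Elkies \cite{E}. The curves linked to $E$ by an isogeny of degree prime to $p$ are the vertices of the restricted product of the $\ell$-isogeny trees, for $\ell\ne p$. The stabilizer of this set of curves in $\operatorname{Gal}(\bar\Q/\Q)$ acts on each tree with finite orbits. So it fixes a vertex or reverses an edge, and for almost all $\ell$ it fixes the vertex of $E$.

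In each tree choose the fixed vertex, or the end of the reversed edge, that is nearest to $E$. This gives a cyclic isogeny $E\to E'$ whose kernel is defined over $\Q(x)$. The conjugates of $E'$ in the isogeny class lie in the product of the reversed edges, on which the stabilizer acts by translations of $(\Z/2\Z)^t$ for some $t$. So $E'$ with the image of $P$ is central.
\end{proof}

\section{Green functions}\label{sec:green}

Give $A=j^*\mathcal O(1)$ the standard metrics, for which $\|1\|_v=1/\max(1,|j|_v)$. For a place $v$ of $\Q$, let $\mu_v$ be the curvature of $A$ divided by $N$. This is a probability measure on $X(\C)$, or on the Berkovich curve over $\C_v$. It is supported above the unit circle, respectively the Gauss point, of the $j$-line.

Let $\gr_v$ be the symmetric Green function with $dd^c\gr_v(x,\cdot)=\mu_v-\delta_x$ and $\int\gr_v(x,\cdot)\,d\mu_v=0$. We extend it bilinearly to divisors. Every nonzero section $s$ of a power of $A$ satisfies
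\begin{equation}\label{eq:jensen}
\log\|s\|_v(y)=\int\log\|s\|_v\,d\mu_v-\gr_v(\operatorname{div}s,y).
\end{equation}
For an algebraic point $x$, choose an algebraic local parameter $u_x$ and put
\[ \gr_v(x,x)=\lim_{y\to x}\bigl(\gr_v(x,y)+\log|u_x(y)|_v\bigr). \]
We write $\sum_v$ for the sum over the places of a large number field, weighted as for the absolute height, and we put $(x\cdot y)=\sum_v\gr_v(x,y)$. By \eqref{eq:jensen}, $\gr_v(j^*\infty,y)=\log^+|j(y)|_v$. So N\'eron's decomposition of the height pairing reads
\begin{equation}\label{eq:neron}
(x\cdot y)=-\dia{x,y}+\frac{h(x)+h(y)}N
\end{equation}
for all $x,y\in X(\bar\Q)$. Here $h$ vanishes at the cusps.

Put $\lambda_v=\log p$ if $v$ lies above $p$ or $\infty$, and $\lambda_v=0$ otherwise.

\begin{lemma}\label{lem:green}
Every $x\in X(\C_v)$ has a neighborhood $U_x$, identified with the open unit disc by a coordinate $t$ vanishing at $x$, such that the following hold.
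\begin{enumerate}[\upshape(a)]
\item $\gr_v(x,y)\ge-O(\lambda_v/p^2)$ for all $y\ne x$.
\item $\gr_v(x,y)=-\log|t(y)|+O(\lambda_v)$ for $y\in U_x\setminus\{x\}$, and $\gr_v(x,y)=O(\lambda_v)$ for $y\notin U_x$.
\item On $U_x$ the bundle $A$ has a generator with $\log\|\cdot\|=O(p\lambda_v)$. On $U_x\times U_y$ the divisor $\Delta_a$ has an equation $\delta$ with $-\log|\delta(x',y')|=\gr_v(\dia ax',y')+O(\lambda_v)$.
\item If $v$ is finite, $c$ is a cusp and $y\notin U_c$, then $\gr_v(c,y)=O(\lambda_v/p^2)$.
\item Let $\theta_v$ be the curvature of the canonically metrized bundle whose height function is $y\mapsto\dia{y,y}$. Then $\int|\gr_v(x,\cdot)|\,d\theta_v\ll\lambda_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Recall that $\theta_v$ is $2g$ times the canonical measure of Arakelov and Zhang \cite{Z}.

\emph{Finite places.} Let $U_x$ be the component of the complement of the skeleton that contains $x$. Then $\gr_v(x,y)$ is the Green function of the skeleton at the retractions of $x$ and $y$, plus $-\log|t(y)|$ if $y\in U_x$. One of the sections $1,j$ of $A$ has norm $1$ on $U_x$. For $v\ne p$ the skeleton is a point, and all claims follow.

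Over $\Z_p[\mu_p]$, the curve has a semistable model that is finite over the $j$-line. Its special fiber consists of two Igusa curves crossing at the supersingular points, with bounded thickness \cite[Ch.~13]{KM}. So the skeleton has two vertices, joined by $\asymp p$ edges of length $\asymp(\log p)/p$. The vertices carry $\mu_p$, and the cusps retract to them.

The resistance between the vertices is $O(p^{-2}\log p)$. Hence the Green function of the skeleton is $O(p^{-2}\log p)$ if one argument is a vertex. In each variable it is concave along the edges, with at most one break, where the slope drops by $1$. So it always lies between $-O(p^{-2}\log p)$ and $O(p^{-1}\log p)$. This gives (a)--(d). It also gives (e), since $\theta_p$ has mass $O(p^2)$ at the vertices and at most $2$ on each edge.

\emph{The infinite place.} The function $\gr=\gr_\infty$ is superharmonic in each variable off the support of $\mu=\mu_\infty$. So in (a) we may assume that $|j(x)|=|j(y)|=1$. Let $K_s$ be the hyperbolic heat kernel of $Y$, and let
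\[ \mathcal G=2\pi\int_0^\infty\Bigl(K_s-\frac1{\operatorname{vol}Y}\Bigr)ds \]
be the hyperbolic Green function. Then $\gr(x,y)=\mathcal G(x,y)-\psi(x)-\psi(y)+\int\psi\,d\mu$, where $\psi(x)=\int\mathcal G(x,\cdot)\,d\mu$. The function $N\psi$ is the pullback of its analogue at level one, so $\psi=O(1/N)$ where $|j|=1$.

The values $K_2(x,x)$ and $K_2(y,y)$ are bounded by their analogues at level one. Selberg's spectral gap $3/16$ therefore gives $K_s(x,y)-1/\operatorname{vol}Y\ll e^{-3s/16}$ for $s\ge2$. We use this for $s\ge11\log p$, and $K_s\ge0$ for smaller $s$. This proves (a).

Let $m_0$ be the measure on the $j$-line whose Euclidean density on the standard fundamental domain is $(\im\tau)^{-2}$ for $\im\tau\le p$, and $p^{-2}e^{-4\pi\im\tau/p}$ for $\im\tau>p$. By \eqref{eq:jensen},
\[ \gr(x,j^*b)=\log^+|j(x)|+\log^+|b|-\log|j(x)-b|\le2\log^+|b|+\log^+\frac1{|j(x)-b|}+\log2. \]
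The integral of the right side against $m_0$ is $O(\log p)$. With (a), this gives
\begin{equation}\label{eq:L1}
\int|\gr(x,\cdot)|\,d(j^*m_0)\ll\log p.
\end{equation}

If $|q(x)|<e^{-4\pi}$ for the parameter $q$ at some cusp, use the coordinate $t=2e^{2\pi}(q-q(x))$. Otherwise the injectivity radius at $x$ is $\gg1$, and we use a hyperbolic ball of small fixed radius, rescaled to the unit disc. In both cases the Euclidean area form is $\ll j^*m_0$ on $|t|<1$, and one of the sections $1,j$ of $A$ has $\log\|\cdot\|=O(p)$ there. In particular, $\mu$ has a potential of size $O(1/p)$ on the disc.

Thus $\gr(x,\cdot)+\log|t|$ is a harmonic function plus $O(1/p)$. By \eqref{eq:L1} it is $O(\log p)$ for $|t|\le1/2$. Outside this smaller disc $\gr(x,\cdot)$ is subharmonic, so it is $O(\log p)$ by the maximum principle and (a). We let $U_x$ be the disc $|t|<1/2$ and replace $t$ by $2t$. This proves (b).

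Let $(\omega_k)$ be an orthonormal basis of holomorphic differentials. The mean value inequality gives $\sum|\omega_k|^2\ll|dt|^2$ on $U_x$. Hence $\theta_\infty\ll j^*m_0$, and (e) follows from \eqref{eq:L1}. Finally, the curvature of $\mathcal O(\Delta)$ with the metric given by $\gr$ is the sum of the two pullbacks of $\mu$ and a fixed multiple of
\[ dd^c\operatorname{Re}\sum_k\int_x^{x'}\omega_k\cdot\overline{\int_y^{y'}\omega_k}. \]
So it has a bounded potential on $U_x\times U_y$, and the metric is within a bounded factor of a flat one. As $\dia aU_x=U_{\dia ax}$, this completes (c).
\end{proof}

\begin{lemma}\label{lem:self}
For all $x\in X(\bar\Q)$ we have $\dia{x,x}=\frac{2g}Nh(x)+O(\log p)$. If $h(x)\ge p^{1+\eps}$ and $H$ is a subgroup of $G$, then
\[ \sum_{a\in H}(x\cdot\dia ax)=-\bigl(\tfrac16+o(1)\bigr)h(x). \]
\end{lemma}

\begin{proof}
The function $x\mapsto\dia{x,\dia ax}$ is the height for a pullback $\mathcal L_a$ of the canonically metrized Poincar\'e bundle. The class of $\mathcal L_1$ is $2g\xi$. For $a\ne1$ the class is $2\xi-\Fix(a)$, where $\Fix(a)$ is the divisor of fixed points of $\dia a$.

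The bundles $2\mathcal L_1\pm2\mathcal L_a$ give the heights of $x\pm\dia ax$ and are semipositive. So the curvature of $\mathcal L_a$ lies between $-\theta_v$ and $\theta_v$. By Lemma~\ref{lem:green}(e), passing to metrics with curvature proportional to $\mu_v$ changes the height by a constant plus $O(\log p)$. We determine the constant at a cusp. This gives the first claim, and for $a\ne1$ it gives
\[ (x\cdot\dia ax)=\frac{\deg\Fix(a)}Nh(x)-\dia{x,\Fix(a)}+O(\log p). \]

Only the at most three elements of order $2$ or $3$ have fixed points. Each has at most $p$ of them, all with $j\in\{0,1728\}$. By the first claim, \eqref{eq:neron} and Lemma~\ref{lem:green}(a), we have $\dia{\Fix(a),\Fix(a)}\ll p\log p$. The Cauchy--Schwarz inequality now shows that the terms with $a\ne1$ contribute $o(h(x))$ in total. The term $a=1$ is given by \eqref{eq:neron}, and $2g/N\to1/6$.
\end{proof}

\section{A lower bound for the height}\label{sec:lower}

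Let $x=(E,P)$ have low degree. A finite place $v$ of $\Q(x)$ has \emph{type} $c\in G$ if $x\in U_c$ at $v$, that is, if $(E,P)$ becomes $(\Gm/q^{p\Z},q^c)$ over $\C_v$. Then $p\mid\ord_vj(x)$, because the Tate uniformization is defined over an extension of degree at most $2$. Define positive integers
\[ B_c=\prod_{v\text{ of type }c}(\mathrm Nv)^{-\ord_v(j(x))/p}. \]
Then $dh\ge p\sum_c\log B_c$, and each prime number divides at most $d$ of the $B_c$.

\begin{lemma}\label{lem:B}
We have $B_c>1$ for at least half of all $c\in G$.
\end{lemma}

\begin{proof}
For $y\in Y(\C)$, write $j(y)=j(\tau)$ with $\tau$ in the standard fundamental domain. Moving $\tau$ to $i\infty$ moves $y$ to a cusp $c_y$, say of width $w$. As a function of $\tau$,
\[ \gr_\infty(y,c_y)-\tfrac1N\log^+|j|-2\pi\bigl(\tfrac1w-\tfrac1N\bigr)\im\tau \]
is bounded and harmonic for $\im\tau\ge1/2$. The minimum principle and Lemma~\ref{lem:green}(a) give
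\begin{equation}\label{eq:cusp}
w\gr_\infty(y,c_y)\ge2\pi\im\tau-\pi-o(1)\ge2.
\end{equation}
Since $\gr_\infty(y,j^*\infty)=\log^+|j(y)|\le2\pi\im\tau+O(1)$, it follows from Lemma~\ref{lem:green}(a) that $\sum p\,|\gr_\infty(y,c)|\ll\log p$, where the sum is over the wide cusps $c\ne c_y$.

Suppose that the lemma fails. Then $\gg p$ wide cusps $c$ have $B_c=1$ and differ from $c_y$ for all $y\in D$. One of them has $\gr_\infty(D,c)\ll dp^{-2}\log p$. By Lemma~\ref{lem:green}(d), the same bound holds for $(D\cdot c)$.

By \eqref{eq:neron}, $(D\cdot c)=dh/N$ does not depend on the cusp. For $y\in D$, the cusp $c_y$ has at most $p/w$ conjugates, so \eqref{eq:cusp} gives $(D\cdot c_y)\ge2/p-O(dp^{-2}\log p)$. Hence $p\ll d\log p$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:cong}
Let $\ell\ne p$ be an odd prime and let $L$ be a positive multiple of $8$. Then
\[ B_c^{\ell-1}\equiv B_{c/\ell}^{\ell-1}\pmod{\ell^{L/4}} \]
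for all but $O(\ell dL+L^{-1}p\log p)$ elements $c\in G$.
\end{lemma}

\begin{proof}
Put $T=T_\ell-1-\ell\dia\ell$ and $Z=TD=Z_+-Z_-$, where $Z_+=T_\ell D$ and $Z_-=D+\ell\dia\ell D$. By the Eichler--Shimura relation, $Z_+$ and $Z_-$ have the same reduction mod $\ell$. So $Z$ has degree zero in each residue disc.

View a modular form of weight two as a differential $\omega$ with at most simple poles at the cusps. Define $\int_Z\omega$ by evaluating an antiderivative on each residue disc, using the branch of the $\ell$-adic logarithm with $\log_\ell\ell=0$. For holomorphic $\omega$ this is the abelian logarithm of $[Z]\in J(\Q)$ paired with $\omega$. By Theorem~\ref{thm:kato}, it vanishes for newforms with $L(f,1)\ne0$.

The Eisenstein series are spanned by the forms $du/u$ with $u$ a modular unit. Consider first the quotients of Siegel units $u_a=(g_{0,a/p}/g_{0,1/p})^{12p}$; see \cite[Ch.~2]{KL}. They are defined over $\Q$ and are units over $\Z[j]$. Their divisors span, over $\Q$, the divisors of degree zero supported on wide cusps. At a wide cusp, $u_a$ is a power of $q$ times a unit of $\Z[[q]]$, and at a narrow cusp it is a unit of $\Z[\mu_p][[q]]$. Taking valuations of $u_a(x)$ gives
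\[ u_a(D)=\pm\prod_cB_c^{\ord_cu_a}. \]

Now let $u$ be any modular unit, and put $u'(y)=u(Ty)$. The Tate curve shows that $u'$ has order zero at the narrow cusps, and that its leading term at the wide cusp $c$ is $\pm q^{(\ell-1)(\ord_cu-\ord_{\ell c}u)}$. So a power of $u'$ is a monomial in the $u_a$. Hence
\[ \int_Z\frac{du}u=\log_\ell u'(D)=\sum_{c\in G}b_c\ord_cu,\qquad b_c=(\ell-1)\log_\ell(B_c/B_{c/\ell}). \]
By Theorem~\ref{thm:BG}, we obtain $\int_Zs_as_b=\sum_cb_c\Res_c(s_as_b)$. In matrix form,
\begin{equation}\label{eq:matrix}
\Lambda:=\Bigl(\int_Zs_as_b\Bigr)_{a,b}=p\,M\operatorname{diag}(b_c)M^{\mathsf T},\qquad M=\bigl(\{ac/p\}-\tfrac12\bigr)_{1\le a,c\le(p-1)/2}.
\end{equation}

We next show that $\Lambda$ is close to a matrix of small rank. Consider the coefficient vectors of the $\Z_\ell$-linear combinations $s$ of the $s_a$ that vanish on $LZ_-$ and at the cusps in the residue discs meeting $Z_-$. They form a saturated submodule of corank $O(\ell dL)$. Let $\omega=ss_b$ for such an $s$.

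On each of these discs, $Z_\pm$ is cut out by a distinguished polynomial $f_\pm$ over an unramified extension of $\Z_\ell$, and $f_+=f_-+\ell f_0$ with $f_0$ integral. Integration by parts on an annulus near the boundary shows that the disc contributes
\[ -\Res\Bigl(\omega\log\frac{f_+}{f_-}\Bigr)=\sum_{k\ge1}\frac{(-\ell)^k}k\Res\frac{f_0^k\,\omega}{f_-^k} \]
to $\int_Z\omega$. These residues are integral, and they vanish for $k\le L$. So $\int_Z\omega\equiv0\bmod\ell^{L/2}$. Therefore $\Lambda$ is a matrix of rank $O(\ell dL)$ plus a matrix divisible by $\ell^{L/2}$.

The matrix $M$ is invertible, since $L(0,\chi)\ne0$ for odd characters $\chi$. The integer $\det(2pM)$ has absolute value at most $p^p$. By the Smith normal form, $M^{-1}$ is a matrix of rank $O(L^{-1}p\log p)$ plus a matrix with entries in $\ell^{-L/8}\Z_\ell$.

Now \eqref{eq:matrix} shows that $\operatorname{diag}(b_c)$ is a matrix of rank $O(\ell dL+L^{-1}p\log p)$ plus a matrix divisible by $\ell^{L/4}$. The number of $b_c$ not divisible by $\ell^{L/4}$ is at most this rank. It remains to discard the at most $2d$ elements $c$ with $\ell\mid B_cB_{c/\ell}$.
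\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Lemma~\ref{lem:B} shows that $j(x)$ is not integral. Put $\eta=\eps/4$ and take a multiple $L$ of $8$ with $L\asymp p^{1-2\eta}/d$. Call $c$ \emph{large} if $\log B_c\ge L/(4p^\eta)$.

Suppose that at most $p^{1-\eta}$ elements are large, and let $\ell\le p^\eta$ be an odd prime. If neither $c$ nor $c/\ell$ is large, then both sides of the congruence in Lemma~\ref{lem:cong} are smaller than the modulus. So $B_c=B_{c/\ell}$ for all but $O(p^{1-\eta})$ elements $c$.

There are $p^{1-o(1)}>2d$ odd integers $n<p/2$ without prime factors above $p^\eta$. For each of them, $B_c=B_{c/n}$ for all but $O(p^{1-\eta}\log p)$ elements $c$. But if $B_c>1$, then $B_c=B_{c/n}$ for at most $d$ values of $n$. Counting pairs $(c,n)$ contradicts Lemma~\ref{lem:B}.

So more than $p^{1-\eta}$ elements are large, and $dh\gg p\cdot p^{1-\eta}\cdot Lp^{-\eta}\gg p^{3-\eps}/d$.
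\end{proof}

\section{The N\'eron--Tate height of the Galois orbit}\label{sec:NT}

Let $x$ be central of low degree, with $W$ as in Definition~\ref{def:central}. Let $H\subseteq G$ be the stabilizer of $D$. It acts freely on $D$, so $\#H$ divides $d$.

For a combination $T$ of the correspondences $\dia bT_n$, let $\mult(T)$ be the multiplicity of the Galois orbit $D$ in $TD$. This is also the number of points of $Tx$ that lie in $D$, counted with multiplicity.

\begin{lemma}\label{lem:mult}
We have $\mult(\dia bT_n)\in\{0,1\}$. If it is $1$, then $n=wr^2$ with $w\in W$, and $br$ lies in a coset $c_wH$ depending only on $w$. The set $W$ has $p^{o(1)}$ elements up to $p^3$.
\end{lemma}

\begin{proof}
A subgroup of order $n$ is the preimage under multiplication by some $r$ of a cyclic subgroup $C$ of order $n/r^2$. It contributes the point $\dia{br}(E/C,P+C)$. The first two claims now follow from centrality.

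Since $\#W\le d$, there are at most $\log_2d$ primes $\ell_i$ such that $w\in W$ is determined by which $\ell_i$ divide it. For each fixed $\sigma>0$, the number of $w\le p^3$ is therefore at most $p^{3\sigma}\prod(1+\ell_i^{-\sigma})=p^{3\sigma+o(1)}$.
\end{proof}

For the rest of this section, \emph{assume that Proposition~\ref{prop:NT} fails for $x$}. Put
\[ \nu(T)=\frac{\dia{TD,D}}{\dia{D,D}},\qquad\nu^+(T)=\mult(T)+p^{-1-\eps}\deg T. \]
The correspondences act on $J(\Q)\otimes\C$ as commuting normal operators. By Theorem~\ref{thm:kato}, $\nu(T)$ is a weighted average of the eigenvalues of $T$ on newforms with $L(f,1)=0$. The weights are nonnegative and do not depend on $T$.

Let $T$ be a nonnegative combination of the $\dia bT_n$ with $n\le p^3$. Then $TD-\mult(T)D$ is effective and disjoint from $D$. Its points have height $h+O(\log p)$, because an isogeny of degree $n$ changes the height of $j$ by $O(\log 2n)$ \cite{Paz}. By \eqref{eq:neron} and Lemma~\ref{lem:green}(a), its pairing with $D$ is at most $3d^2h\deg(T)/N$. Our assumption therefore gives $\nu(T)\le\nu^+(T)$. So for such $T$, the linear functionals
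\[ \alpha(T)=\nu^+(T)-\nu(T)\qquad\text{and}\qquad\|T\|=\nu^+(T)+\alpha(T) \]
satisfy $\alpha(T)\ge0$ and $\|T\|\ge|\nu(T)|$.

We put $\eta=\eps/100$, $Q=p^{1-\eps/2}$ and
\[ [m,n]=\frac1{mn}\dia m^{-1}T_{mn}. \]
This is defined whenever $m$ and $mn$ are positive integers prime to $p$. Its degree is $p^{o(1)}$ for $mn\le p^3$. In sums, $m$ and $n$ are positive integers prime to $p$. The letter $U$ denotes any correspondence $\dia bT_k^*$ with $k\le p^\eta$.

\begin{lemma}\label{lem:window}
For $R\ge1$ we have $\displaystyle\sum_{R<mn\le p^{1+\eta}/2}\|U[m,n]\|\ll p^{1-\eps+6\eta}/R$.
\end{lemma}

\begin{proof}
Let $M,M'\ge1$ with $MM'=p^{1+\eta}$, and put $\sigma=p^\eta$. Applying the Fricke involution to both factors gives, for every newform,
\[ \bar f(i/M)f(i/M')=\sigma^2\bar f(i\sigma/M)f(i\sigma/M'). \]
We expand both sides. The Fourier coefficients with index divisible by $p$ contribute $O(p^{1/2+2\eta})$, since $|a_n|\le n^{1/2+o(1)}$. For the others we use \eqref{eq:hecke} and $\sum_{r\ge1}re^{-2rt}=1/(4\sinh^2t)$; the terms with $p\mid r$ are negligible. We obtain
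\[ \sum_{m,n}\phi\Bigl(\frac{\pi m}M+\frac{\pi n}{M'}\Bigr)mn\,\nu(U[m,n])\ll p^{1/2+4\eta},\qquad\phi(t)=\frac1{\sinh^2t}-\frac{\sigma^2}{\sinh^2\sigma t}. \]
The function $\phi$ increases with $\sigma$ and equals $\cosh^{-2}t$ for $\sigma=2$. So $\cosh^{-2}t\le\phi(t)\ll\sigma^2e^{-t}$. In particular, we may restrict the sum to $mn\le p^{1+2\eta}$.

By Lemma~\ref{lem:mult}, $\mult(U[m,n])$ vanishes unless $mn$ lies in one of $p^{o(1)}$ square classes. So the restricted sum with $\nu^+$ in place of $\nu$ is at most
\[ \sigma^2p^{\eta+o(1)}\bigl(p^{1/2+\eta}+p^{-1-\eps}(MM')^2\bigr)\le p^{1-\eps+5\eta+o(1)}. \]
As $\|\cdot\|=2\nu^+-\nu$, this also bounds $\sum_{m\le M,\,n\le M'}mn\|U[m,n]\|$. The region $mn\le p^{1+\eta}/2$ is covered by $O(\log p)$ such rectangles.
\end{proof}

The next lemma uses the vanishing of $L(f,1)$.

\begin{lemma}\label{lem:rel}
\begin{enumerate}[\upshape(a)]
\item $\sum_{mn\le Q}\|U[m,n]\|\ll\sum_{mn\le Q}\mult(U[m,n])+p^{-\eps/3}$.
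\item For $s\asymp1/\log p$ there is $\gamma_s=1+o(1)$, independent of $U$, such that
\[ \sum_{mn\le Q}\bigl(m^{-s}-\gamma_s(n/p)^s\bigr)\nu(U[m,n])\ll p^{-\eps/5}. \]
\item For $m\le p^{\eta/8}$ and $b\in G$ we have $\sum_{n\le Q,\ m\mid n}\nu(\dia bT_n)/n\ll p^{-\eps/5}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L(f,1)=0$, and let $\Lambda(f,w)=p^{w/2}(2\pi)^{-w}\Gamma(w)L(f,w)$. The function
\[ \Lambda(f,1+w)\,\Lambda(\bar f,1+s+w)\Bigl(\frac1w+\frac1{w+s}\Bigr) \]
is entire and changes sign under $w\mapsto-s-w$. So its integral over $\operatorname{Re}w=2$ vanishes. We expand the Dirichlet series and use \eqref{eq:hecke}. The indices divisible by $p$ contribute $O(p^{-1/2+o(1)})$. Thus $\sum V(m,n)[m,n]$ has eigenvalue $O(p^{-1/2+o(1)})$ on $f$, where
\[ V(m,n)=\frac{m^{-s}}{2\pi i\,C(s)}\int_{(2)}\Bigl(\frac p{mn}\Bigr)^w\frac{\Gamma(1+w)\Gamma(1+s+w)}{(2\pi)^{s+2w}}\zeta(1+s+2w)\frac{s+2w}{w(w+s)}\,dw \]
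and $C(s)=(2\pi)^{-s}\Gamma(1+s)\zeta(1+s)$. Moving the contour to the right shows that $V(m,n)$ decays faster than any power of $mn/p$ for $mn\ge p$. Moving it to $\operatorname{Re}w=-1/2$ gives
\[ V(m,n)=m^{-s}-\gamma_s(n/p)^s+O\bigl((mn/p)^{1/2}\bigr),\qquad\gamma_s=-C(-s)/C(s). \]
By Lemma~\ref{lem:window}, we get $\sum_{mn\le Q}V(m,n)\nu(U[m,n])\ll p^{-\eps/3}$.

For $mn\le Q$ we have $V(m,n)>0$ and $V(m,n)\asymp1$. Since $\|\cdot\|=2\nu^+-\nu$, this gives (a). The right side of (a) is trivially at most $p^{\eta+o(1)}$. So we can drop the error term in $V$, which gives (b).

For (c), the functional equation and $L(f,1)=0$ show that $\sum_{n\ge1}(a_n/n)e^{-2\pi n/R}$, summed over all $n$, is negligible for $R\ge p^{1+\eta/4}$. If $\chi$ is the character of $f$, then
\[ a_{mn}=\sum_{r\mid\gcd(m,n)}\mu(r)\chi(r)\,r\,a_{m/r}a_{n/r}. \]
So the sum over the multiples of $m$ is also negligible, for $R=p^{1+\eta/2}$. The terms with $p\mid n$ contribute $O(p^{-1/2+\eta})$. After averaging over $f$, we remove the terms with $n>Q$ by Lemma~\ref{lem:window}, and the exponential factor by (a).
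\end{proof}

We now show that $\alpha([m,n])$ has almost no mass at large $m$. Otherwise (b) would prescribe how often $m$ is divisible by a given integer, in a way that is incompatible with $\alpha\ge0$. The argument is modeled on the fact that absolutely monotonic functions are analytic.

\begin{lemma}\label{lem:convex}
Let $z=p^\theta$, where $\theta>0$ is fixed and small enough in terms of $\eps$. Then
\[ \sum_{m>z,\ mn\le Q}\alpha([m,n])\le z^{-1/4}. \]
\end{lemma}

\begin{proof}
Put
\[ F_e(s)=\sum_{m>z,\ e\mid m,\ mn\le Q}\alpha([m,n])\,m^{-s},\qquad F=F_1, \]
and suppose that $F(0)>z^{-1/4}$. Let $\kappa_0$ be an integer that is large in terms of $\eps$. Let $\kappa$ be one of the numbers $3^i\kappa_0$ with $0\le i\le20/\eta$. We require $\theta<\eta/(8\kappa)$ for all of them.

\emph{Step 1: auxiliary primes.} Let $\mathcal E\subset G$ be the union of the at most $z^3$ cosets $(r/m)c_w^{-1}H$ with $r,m,w\le z$. Put $I=\lfloor\eta\kappa/2\rfloor$. We claim that there is a product $k_0$ of $I$ distinct primes in $[p^{1/\kappa},2p^{1/\kappa}]$ that is coprime to all $w\in W$ with $w\le p^3$, and has no divisor greater than $1$ in $\mathcal E$.

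Choose the primes one at a time. At each stage we must avoid $p^{o(1)}$ primes and $O(z^3)$ cosets of $H$. If this were impossible, one coset would contain at least $p^{1/\kappa-3\theta-o(1)}$ primes of the interval. The products of $\kappa-1$ of these are distinct integers below $p/2$ in a single coset. This gives $\#H\ge p^{1-1/\kappa-3\theta\kappa-o(1)}>d$, a contradiction. Note that $k_0\le p^\eta$.

\emph{Step 2: twisting the relation.} Let $k\mid k_0$. By \eqref{eq:hecke},
\begin{equation}\label{eq:twist}
T_k^*[m,n]=\sum_{ee'=k,\ e'\mid mn}e\,[em,n/e'].
\end{equation}
We show that the terms with $e'\nmid n$, summed over $mn\le Q$, have $\|\cdot\|\ll z^{-1/3}$. For such a term, $b=e'/\gcd(e',n)$ exceeds $1$ and divides $m$, and the term also occurs in $\dia b^{-1}T_{k/b}^*[m/b,n]$. By Lemma~\ref{lem:rel}(a), it suffices to bound
\[ \sum_{mn\le Q}\mult\bigl(\dia b^{-1}T_{k/b}^*[m,n]\bigr)\qquad\text{for }1<b\mid k. \]
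Expand this by \eqref{eq:twist}, now with $ee'=k/b$. A term can contribute only if its index $M=emn/e'$ has the form $wr^2$, and it then contributes at most $e/M$. Each $M$ arises $p^{o(1)}$ times. There are three cases.
\begin{itemize}
\item If $e>1$, then $e\mid r$, and the total is at most $p^{o(1)}/e$.
\item If $e=1$ and $M>z$, the total is at most $p^{o(1)}z^{-1/2}$.
\item If $e=1$ and $M\le z$, write $m=m_0e_0$ with $m_0\mid M$ and $e_0\mid e'$. Lemma~\ref{lem:mult} would give $be_0\in(r/m_0)c_w^{-1}H\subseteq\mathcal E$. So there is no contribution.
\end{itemize}
This proves the bound. The estimates in the first two cases also show that
\begin{equation}\label{eq:nuplus}
e\sum_{m>z,\ e\mid m,\ mn\le Q}\nu^+([m,n])\ll z^{-1/3}\qquad\text{for }e\mid k_0.
\end{equation}

Let $s=t\kappa/\log p$ with $t\in\{1,2,3\}$. Apply Lemma~\ref{lem:rel}(b) with $U=T_k^*$, keep the terms with $e'\mid n$, and rename $(em,n/e')$ as $(m,n)$. The range becomes $mn\le Qe/e'$, which we may replace by $mn\le Q$ by Lemma~\ref{lem:window}. For $m>z$ we may replace $\nu$ by $-\alpha$, by \eqref{eq:nuplus}. The terms with $m\le z$ have $e=1$, and $\sum_{m\le z}m^{-s}\nu([m,n])\ll zp^{-\eps/5}$ by Lemma~\ref{lem:rel}(c). What remains is
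\[ \sum_{ee'=k}e^{1+s}\sum_{\substack{m>z,\ e\mid m\\ mn\le Q}}\alpha([m,n])m^{-s}\Bigl(1-\gamma_s\Bigl(\frac{e'mn}{ep}\Bigr)^s\Bigr)=k^sB(s)+O(z^{-1/3}), \]
where $B(s)=-\gamma_s\sum_{m\le z,\ mn\le Q}(n/p)^s\nu([m,n])$ does not depend on $k$.

The last factor on the left lies between $1-2\delta$ and $1$, where $\delta=\exp(-\eps\kappa/4)$. Also $F(s)\gg z^{-1/4}$, so the error term is $o(F(s))$. Eliminating $B(s)$ by means of the case $k=1$, we find
\[ \sum_{e\mid k}e^{1+s}F_e(s)=k^sF(s)\bigl(1+O(\delta)\bigr)\qquad\text{for all }k\mid k_0, \]
with an absolute implied constant. M\"obius inversion gives
\[ k_0F_{k_0}(s)=F(s)\Bigl(\prod_{\ell\mid k_0}(1-\ell^{-s})+O(2^I\delta)\Bigr). \]
The product tends to $(1-\exp(-t))^I\ge2^{-I}$, and $4^I\delta$ is small when $\kappa_0$ is large. Hence
\begin{equation}\label{eq:ratio}
0.9\le\frac{k_0F_{k_0}(s)}{(1-\exp(-t))^IF(s)}\le1.1.
\end{equation}

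\emph{Step 3: convexity.} Since $\alpha\ge0$, the function $\log F_{k_0}$ is convex. So is $\varphi(u)=\log F(u/\log p)$, and $-1\le\varphi'\le0$. We have
\[ \frac{(1-\exp(-2))^2}{(1-\exp(-1))(1-\exp(-3))}>\frac65. \]
So \eqref{eq:ratio} for $t=1,2,3$ and the convexity of $\log F_{k_0}$ give
\[ \kappa\bigl(\varphi'(3\kappa)-\varphi'(\kappa)\bigr)\ge\varphi(\kappa)+\varphi(3\kappa)-2\varphi(2\kappa)\ge I\log\tfrac65-\log2\ge\frac{\eta\kappa}{20}. \]
Dividing by $\kappa$ and summing over our values of $\kappa$, we see that $\varphi'$ increases by more than $1$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:NT}]
We have $\nu([n,1])=\nu(T_n^*)/n=\nu(T_n)/n$. So Lemma~\ref{lem:convex} and \eqref{eq:nuplus} with $e=1$ give
\[ \sum_{z<n\le Q}|\nu(T_n)|/n\ll z^{-1/4}. \]
Multiply the estimate of Lemma~\ref{lem:rel}(c), with $b=1$, by $\mu(m)$, and sum over $m\le z$. The resulting coefficient of $\nu(T_n)/n$ is $1$ for $n=1$, is $0$ for $1<n\le z$, and has absolute value at most $p^{o(1)}$ for $n>z$. Hence $1=\nu(T_1)\ll p^{o(1)}z^{-1/4}+zp^{-\eps/5}$, which is false. So our assumption was wrong.
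\end{proof}

\section{Correspondences with many fixed points}\label{sec:corr}

Let $\Phi$ be the sum of the two fiber classes on $X\times X$.

\begin{proposition}\label{prop:nef}
The class $p^{1+\eps/2}\Phi-\Delta$ is nef. Hence so is $p^{1+\eps/2}\Phi-\Delta_a$ for every $a\in G$.
\end{proposition}

\begin{proof}
Call an irreducible curve in $(X\times X)_\C$ \emph{bad} if it has negative intersection with this class. The fibers and $\Delta$ are not bad.

\emph{Step 1: bad curves have small total degree.} Let $C$ be a sum of distinct bad curves, with degrees $e_1,e_2$ over the two factors, and put $e=e_1+e_2$. Adjunction on each component gives $C^2\ge-(2g-2)e$. By the Hodge index theorem,
\[ (p^{1+\eps/2}-1)^2e^2\le(\Delta\cdot C-e)^2\le2g(2e_1e_2-C^2)\le ge^2+4g^2e. \]
So $e\ll p^{2-\eps}$, and there are only finitely many bad curves. From now on, $C$ is the sum of all of them. It is symmetric, defined over $\Q$, and stable under the diagonal action of $G$.

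\emph{Step 2: bad curves are modular.} The endomorphism of $J$ given by $C$ commutes with $\dia2$, and its reduction mod $2$ commutes with Frobenius. By the Eichler--Shimura relation, it commutes with $T_2$. So for all points $y,y'$, the divisors $T_2Cy+CT_2y'$ and $CT_2y+T_2Cy'$ are linearly equivalent. Their degree is $O(p^{2-\eps})$, so they are equal by Theorem~\ref{thm:gon}. Thus $T_2Cy-CT_2y$ does not depend on $y$. As no fibers occur in $C$, we get $T_2\circ C=C\circ T_2$ as cycles.

A finite set that is stable under $T_2$ consists of cusps. It follows that $C$ sends cusps to cusps, and by symmetry it sends $Y$ to $Y$. For $y\in Y$, let $R(y)$ be the total ramification above $y$ of the first projection of the normalization of $C$. The branches of $T_2$ on $Y$ are local isomorphisms. Comparing the branches of the two compositions gives $3R(y)=\sum_{y'\in T_2y}R(y')$. If $R\ne0$, the set where $R$ is maximal would be finite and stable under $T_2$. So $R=0$.

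Each normalized component of $C$ is therefore \'etale over $Y$ for both projections. It is the image $C_\gamma$ of $\{(\tau,\gamma\tau)\}$ for some $\gamma$ in the commensurator $\mathrm{PGL}_2^+(\Q)$ of $\Gamma=\Gamma_1(p)$. We take $\gamma$ to be a primitive integral matrix, of determinant $n$. Let $e_\gamma$ be the degree of $C_\gamma$ over either factor.

\emph{Step 3: modular curves are not bad.} A branch of $C_\gamma\ne\Delta$ at a cusp of $\Delta$ has the form $t\mapsto(t^a,\zeta t^b)$, and meets $\Delta$ with multiplicity $\min(a,b)$. So the cusps contribute at most $pe_\gamma$ to $\Delta\cdot C_\gamma$.

The other branches that meet $\Delta$ do so transversally. They come from triples $(E,\beta,P)$, where $\beta\in\operatorname{End}(E)\setminus\Z$ has matrix in $\pm\Gamma\gamma\Gamma$ with respect to a basis adapted to $P$. The number of pairs $(E,\beta)$ with $\deg\beta=n$ is $\ll n^{1+o(1)}$, by the Kronecker--Hurwitz class number relation.

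The degree $e_\gamma$ is at least the size of the $\Gamma$-orbit of the kernel of the cyclic isogeny defined by $\gamma$, and likewise for the dual isogeny. Such an orbit has size at least $n$ if the kernel does not contain the marked point, and at least $n/p$ otherwise.

Suppose first that $e_\gamma\ge n$. Then $n\ll p^{2-\eps}$, so $\beta$ is not a scalar on $E[p]$. The Weil pairing of $P$ and $\beta P$ is then a nonzero quadratic form in $P$, and the double coset fixes its value up to sign. This leaves $O(p)$ choices for $P$. Hence $\Delta\cdot C_\gamma\le p^{1+o(1)}e_\gamma$, and $C_\gamma$ is not bad.

Otherwise both kernels contain the marked points, so $\gamma\equiv\left(\begin{smallmatrix}0&*\\0&0\end{smallmatrix}\right)\bmod p$ and $n\le p^3$. At $p$, the double coset of $\gamma$ contains an antidiagonal matrix $w$, and $\delta w\delta=w$ for $\delta=\operatorname{diag}(b,b^{-1})$. By strong approximation, $C_\gamma$ is stable under all $(\dia b,\dia b^{-1})$. So the union $C'$ of its diagonal translates contains its translates by all $(1,\dia{b^2})$, and $\Phi\cdot C'\gg p\cdot n/p=n$. Every triple for $C'$ has $P\in\ker\beta$, which again leaves $O(p)$ choices. Hence $\Delta\cdot C'\le p^{1+o(1)}\Phi\cdot C'$, although all components of $C'$ are bad. We conclude that $C=0$.
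\end{proof}

\section{An upper bound for the height}\label{sec:upper}

Let $x$ be central of low degree. Let $H$ be the stabilizer of $D$, and put $r=\#H$. Let $D_1,\dots,D_b$ be the distinct diamond translates of $D$. They are disjoint, and $b=(p-1)/(2r)$. Put
\[ M=\sum_{a\in H}\Delta_a,\qquad Z=\bigcup_{i=1}^b(D_i\times D_i)\setminus M. \]
For $z=(y_1,y_2)\notin M$, write $\gr_v(M,z)=\sum_{a\in H}\gr_v(\dia ay_1,y_2)$ and $(M\cdot z)=\sum_v\gr_v(M,z)$.

Choose a rational number $\rho$ between $7p^{\eps-1}d$ and $8p^{\eps-1}d$. Then $\rho=o(1)$. By Proposition~\ref{prop:NT}, \eqref{eq:neron} and Galois invariance,
\begin{equation}\label{eq:cheap}
(D_i\cdot y)\ge-\rho h\qquad\text{for }y\in D_i.
\end{equation}
With Lemma~\ref{lem:self}, this gives $\sum_{y'\in D_i\setminus Hy}(y\cdot y')\ge h/7$. In particular $r<d$, so $r\le d/2$. Therefore
\begin{equation}\label{eq:gain}
\#Z\ge\frac{bd^2}2,\qquad\frac1{\#Z}\sum_{z\in Z}(M\cdot z)\ge\frac{rh}{7d}.
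\end{equation}

Let $m$ be a large and sufficiently divisible integer. It will tend to infinity with $p$ and $x$ fixed. Put
\[ k=\frac{rm}{100d},\qquad\sigma=\min\Bigl(\frac12,\frac r{100d\rho}\Bigr),\qquad V=H^0(X\times X,A^k\boxtimes A^k). \]

\begin{lemma}\label{lem:jets}
The sections in $V$ that vanish to order $m$ along $M$ surject onto $\bigoplus_{z\in Z}\mathcal O_z/\mathfrak m_z^{\sigma m}$.
\end{lemma}

\begin{proof}
Blow up $Z$, with exceptional divisor $\mathcal Z$. The set $Z$ lies on $bd$ fibers of each projection, so $bd\,\Phi-\mathcal Z$ is nef. Hence $\lambda\Phi-\mathcal Z$ is ample for $\lambda>bd$. By Proposition~\ref{prop:nef}, $rp^{1+\eps/2}\Phi-M$ is nef. We have
\[ rp^{1+\eps/2}+\sigma bd\le rp^{1+\eps/2}+\frac p{200\rho}<\frac{rN}{100d}=\frac{kN}m. \]
So $(kN/m)\Phi-M-\sigma\mathcal Z$ is ample, and Serre vanishing applies.
\end{proof}

The next lemma explains the role of \eqref{eq:cheap}. At a single point, each derivative would cost about $h/6$. For a section that vanishes on all of $D_i\times D_i$, it costs only about $\rho h$.

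\begin{lemma}\label{lem:schwarz}
Let $s\le m$. Suppose that $F\in V\otimes\C_v$ vanishes to order $m$ along $M$ and to order $s$ on $Z$. Let $z=(y_1,y_2)\in Z\cap(D_i\times D_i)$. Let $c$ be the coefficient of $u_{y_1}^{s_1}u_{y_2}^{s_2}$ in $F$ at $z$, where $s_1+s_2=s$. Then
\begin{align*}
\log\|c\|_v\le{}&\log\sup\|F\|_v-(m-s)\gr_v(M,z)-s_1\gr_v(D_i,y_1)-s_2\gr_v(D_i,y_2)\\
&+O\bigl((kp+mr+sd)\lambda_v\bigr).
\end{align*}
\end{lemma}

\begin{proof}
We may assume that $\sup\|F\|_v=1$. By \eqref{eq:jensen} in the second variable and Lemma~\ref{lem:green}(a), we have $\log\|F\|_v+(m-s)\gr_v(M,\cdot)\le O(k\lambda_v)$ everywhere off $M$.

On $U_{y_1}\times U_{y_2}$, use the generators of $A$ and the equation $\delta$ of $M$ given by Lemma~\ref{lem:green}(c), and write $F=\delta^{m-s}F_0$. Then $\log|F_0|\le O((kp+mr)\lambda_v)$. Since $\delta^s$ divides $F_0$, the function $F_0$ vanishes to order $s$ at every point of $D_i\times D_i$ in the polydisc, including the points on $M$.

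For $l=1,2$, let $t_l$ be the coordinate on $U_{y_l}$. Let $f_l(t_l)$ be the monic polynomial whose roots are the points of $D_i$ in this disc. If $v$ is infinite, we use only the points with $|t_l|\le1/2$. Consider the double residue of
\[ \frac{F_0\,dt_1\,dt_2}{t_1t_2\,f_1(t_1)^{s_1}f_2(t_2)^{s_2}} \]
on a torus of radius tending to $1$. The local residues at points other than $(0,0)$ involve only Taylor coefficients of $F_0$ of order less than $s$, so they vanish. The residue at $(0,0)$ is $c_0f_1'(0)^{-s_1}f_2'(0)^{-s_2}$, where $c_0$ is the coefficient of $t_1^{s_1}t_2^{s_2}$ in $F_0$. Hence
\[ \log|c_0|\le\log\sup|F_0|+s_1\log|f_1'(0)|+s_2\log|f_2'(0)|+O(sd\lambda_v). \]
By Lemma~\ref{lem:green}(b),
\[ \log|f_l'(0)|+\log|dt_l/du_{y_l}|(y_l)=-\gr_v(D_i,y_l)+O(d\lambda_v). \]
Finally, $\log|\delta(z)|=-\gr_v(M,z)+O(r\lambda_v)$. Together these give the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
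A splitting $j_*\mathcal O_X=\bigoplus\mathcal O(-d_i)$ gives functions $w_i$ such that, for all $k$, the $w_ij^n$ with $0\le n\le k-d_i$ form a basis of $H^0(X,A^k)$. We give $V$ the product basis. Let $|\cdot|_v$ be the Euclidean norm in this basis at infinite places, and the maximum norm at finite places. Then $\sup\|F\|_v\le C_v|F|_v$, with $\sum_v\log C_v=O_p(\log m)$.

Let $\psi_1,\dots,\psi_n$ be linearly independent linear forms on $V\otimes\bar\Q$. Define the \emph{cost} of $\psi_i$ as $\sum_v\log$ of the $v$-adic norm of its restriction to $\bigcap_{l<i}\ker\psi_l$. The sum of all costs is $\sum_v\log|\psi_1\wedge\dots\wedge\psi_n|_v$, which is nonnegative by the product formula. We apply this to two consecutive groups of forms.

\emph{The first group} cuts out the sections that vanish to order $m$ along $M$. For each $a\in H$, and for $s=0,\dots,m-1$ in turn, take the Taylor coefficients of order $s$ in the second variable at points $(y,\dia ay)$ with $j(y)$ a root of unity. We omit forms that depend linearly on earlier ones.

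If $F$ vanishes to order $s$ along $\Delta_a$, these coefficients are values of a section of a line bundle of degree $2kN+s(2g-2)\ll mp^2$ on $\Delta_a$. So $O(mp^2)$ of them force vanishing to order $s+1$, and the group has $O(rm^2p^2)$ members. Since $h(y)=0$, \eqref{eq:jensen} and Lemma~\ref{lem:green}(a) bound the cost of each by
\[ -s\,(y\cdot y)+O(k\log p)+O_p(\log m). \]
By \eqref{eq:neron} and Lemma~\ref{lem:self}, this is $O(m\log p)$. So the first group costs at most $O(rm^3p^2\log p)$.

\emph{The second group} consists of all Taylor coefficients of order $s<\sigma m$ at all points of $Z$, ordered by increasing $s$. By Lemma~\ref{lem:jets}, the two groups together are linearly independent. Trivializing $A^k\boxtimes A^k$ at $z\in Z$ contributes $2kh$ to the cost. By Lemma~\ref{lem:schwarz} and \eqref{eq:cheap}, a coefficient of order $s$ at $z$ therefore costs at most
\[ 2kh-(m-s)(M\cdot z)+s\rho h+O\bigl((kp+mr+sd)\log p\bigr)+O_p(\log m). \]
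We average over $z$, using \eqref{eq:gain} and $s\le\sigma m$. Since $h\ge p^{1+\eps}$, the error terms are $o(mrh/d)$. So the average is at most
\[ \Bigl(\frac1{50}-\frac1{14}+\frac1{100}+o(1)\Bigr)\frac{mrh}d\le-\frac{mrh}{25d}. \]
The second group has $\gg bd^2\sigma^2m^2$ members, and $br\gg p$.

The total cost is nonnegative, so $\sigma^2m^3p\,dh\ll rm^3p^2\log p$, that is,
\[ \sigma^2dh\ll rp\log p. \]
If $\sigma=1/2$, then $h\ll p\log p$, contrary to Proposition~\ref{prop:lower}. So $\sigma=r/(100d\rho)$, and
\[ h\ll\frac{d\rho^2p\log p}r\ll d^3p^{2\eps-1}\log p.\qedhere \]
\end{proof}

\end{document}
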